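\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\sE}{\mathsf E}
\newcommand{\sM}{\mathsf M}
\newcommand{\sJ}{\mathsf J}

\title{One-dependent colorings of bounded degree graphs\\ by least squares}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $1$-dependent proper colorings that are symmetric in the colors and have the Holroyd--Liggett law along paths. Liggett and Tang found such a coloring of a ray with two leaves attached to its endpoint, and asked about larger graphs. We construct one on every graph of maximum degree $\Delta\ge2$, with any number $q\ge 10(\Delta-1)$ of colors. It has the Holroyd--Liggett law on every induced path and is invariant under all automorphisms. On the regular tree the number of colors is optimal within a factor $10/e$. The cylinder probabilities come from a least-squares recursion. We also obtain $1$-dependent colorings with prescribed one-vertex distributions, and close with some open problems.
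\end{abstract}

\noindent\emph{MSC:} 60C05, 05C15.\quad
\emph{Keywords:} one-dependent processes, random colorings, regular trees, least squares.

\section{Introduction and main results}\label{sc1}

The simplest way to produce a finitely dependent process is to apply a finite-range rule to independent and identically distributed random variables. No such rule colors the integers properly; see \cite{HSW}. Holroyd and Liggett \cite{HL16} discovered that stationary finitely dependent proper colorings of $\mathbb Z$ exist nevertheless. Their construction rests on exact cancellations along a line, and it has been difficult to carry it over to graphs that branch. We first fix the terminology. All graphs are simple and at most countable.

\begin{definition}
Let $X=(X_v)_{v\in V}$ be a process on a graph $G$ with vertex set $V$.
\begin{itemize}
\item $X$ is a \textbf{$q$-coloring} if its values lie in $[q]:=\{1,\dots,q\}$ and adjacent vertices almost surely receive different values.
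\item $X$ is \textbf{$k$-dependent} if $(X_v)_{v\in U}$ and $(X_v)_{v\in W}$ are independent for all $U,W\subseteq V$ whose distance exceeds $k$.
\end{itemize}
\end{definition}

For $q\ge4$, put $P^*(\emptyset)=1$, put $P^*({\bf x})=0$ if two consecutive letters of the word ${\bf x}\in[q]^n$ agree, and otherwise put
\begin{equation}\label{eq:HL}
P^*({\bf x})=\frac1{D(n+1)}\sum_{j=1}^n C(n-2j+1)\,P^*(\widehat{\bf x}_j).
\end{equation}
Here $\widehat{\bf x}_j$ is ${\bf x}$ without its $j$th letter, $C(m)=T_{|m|}(\sqrt q/2)$ and $D(m)=\sqrt q\,U_{m-1}(\sqrt q/2)$, where $T_m$ and $U_m$ are the Chebyshev polynomials. Holroyd and Liggett \cite{HL15} proved that these are the cylinder probabilities of a stationary $1$-dependent $q$-coloring of $\mathbb Z$. Its law is invariant under reflection and under permutations of the colors, and every proper word has positive probability.

Liggett and Tang \cite{LT} proposed to extend this coloring to other graphs. They looked for $1$-dependent $q$-colorings with the first two of the following properties, and singled out the third as a main open problem for $\mathbb Z^d$ and for regular trees:
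\begin{enumerate}
\item[(i)] permuting the colors does not change the law;
\item[(ii)] the colors along every induced path have the law \eqref{eq:HL};
\item[(iii)] automorphisms of the graph do not change the law.
\end{enumerate}
In a tree every path is induced. In other graphs the word ``induced'' is necessary, because under \eqref{eq:HL} any two nonconsecutive letters agree with positive probability.

Let $\mathscr S^d$ consist of $d$ infinite rays joined at a center, and let $\mathscr S^3_{(m,n,\infty)}$ be the subgraph of $\mathscr S^3$ in which two rays are cut to lengths $m$ and $n$. The main theorem of \cite{LT} gives a $1$-dependent $q$-coloring of $\mathscr S^3_{(1,1,\infty)}$ satisfying (i)--(ii) for each $q\ge5$. Already for $\mathscr S^3_{(1,2,\infty)}$, it was left open whether any number of colors suffices.

Later work obtained (iii) by allowing a longer range of dependence. Holroyd \cite{H23} constructed an isometry-invariant finitely dependent $4$-coloring of $\mathbb Z^d$, and asked whether range one is possible with more colors. Tim\'ar \cite{T26} constructed an invariant $4$-dependent coloring of every graph of maximum degree $\Delta$ with $4^{\Delta(\Delta+1)/2}$ colors, and an invariant $2$-dependent coloring with $3^{\Delta(\Delta+1)/2}$ colors in the unimodular transitive case. Akbari et al.\ \cite{A25} obtained $\Delta+1$ colors with a range depending on $\Delta$. None of these results gives range one or property (ii).

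Lower bounds come from a single color class, which is a $1$-dependent hard-core process. By the work of Shearer \cite{Sh} and Scott and Sokal \cite{SS}, as applied in \cite{HL16}, a $1$-dependent coloring of the $\Delta$-regular tree $\mathbb T_\Delta$ with identically distributed colors satisfies
\begin{equation}\label{eq:lower}
\mathbb P(X_v=a)\le\frac{(\Delta-1)^{\Delta-1}}{\Delta^\Delta}<\frac1{e(\Delta-1)}\qquad\text{for every color }a.
\end{equation}
Similarly, a stationary $1$-dependent coloring of $\mathbb Z^d$ needs at least $(d+1)^{d+1}/d^d>ed$ colors \cite{HL16}.

Our aim is to obtain (i)--(iii) together on all graphs of bounded degree. The obstacle identified in \cite{LT} is that \eqref{eq:HL} joins the two neighbors of a deleted vertex, which has no clear analogue at higher degree. We replace it by a recursion that makes sense on any graph. Let $P_\emptyset=1$. For a nonempty finite graph $H$, let $P_H$ be the function $f:[q]^{V(H)}\to\mathbb R$ that
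\begin{equation}\label{eq:LS}
\text{minimizes }\sum_{\bf x}f({\bf x})^2\quad\text{subject to}\quad
\begin{cases}
f({\bf x})=0&\text{if ${\bf x}$ is not proper},\\[2pt]
\sum_{x_v}f({\bf x})=P_{H-v}\big((x_w)_{w\ne v}\big)&\text{for all }v\in V(H).
\end{cases}
\end{equation}
Neither nonnegativity nor independence is imposed. Our main result says that both hold.

\begin{theorem}\label{thm:main}
Let $\Delta\ge2$ and $q\ge10(\Delta-1)$, and let $G$ be a graph of maximum degree at most $\Delta$. For every finite induced subgraph $H$ of $G$, the recursion \eqref{eq:LS} is solvable and $P_H$ is strictly positive on proper colorings. The functions $P_H$ are the cylinder probabilities of a $1$-dependent $q$-coloring of $G$ that satisfies {\rm(i)}, {\rm(ii)} and {\rm(iii)}.
\end{theorem}

In particular, $\mathscr S^3$ and all its subgraphs $\mathscr S^3_{(m,n,\infty)}$ have such a coloring for $q\ge20$, and $\mathscr S^d$ has one for $q\ge10(d-1)$. This settles the existence questions in Problems 3 and 4 of \cite{LT}. The case $G=\mathbb Z^d$ answers Question 1 of \cite{H23}.

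Let $q(G)$ be the least $q\ge4$ for which $G$ has a $1$-dependent $q$-coloring satisfying (i)--(iii). Theorem \ref{thm:main} and the lower bounds above determine its order of growth.

\begin{corollary}\label{cor}
For $\Delta\ge3$ and $d\ge2$,
\[
e(\Delta-1)<q(\mathbb T_\Delta)\le10(\Delta-1)\qquad\text{and}\qquad ed<q(\mathbb Z^d)\le20d-10.
\]
\end{corollary}

\begin{center}
\begin{tabular}{|c|c|c|c|c|c|c|}
\hline
$\Delta$&3&4&5&6&7&8\\\hline
lower bound from \eqref{eq:lower}&7&10&13&15&18&21\\\hline
upper bound from Theorem \ref{thm:main}&20&30&40&50&60&70\\\hline
\end{tabular}\\[5pt]
TABLE 1. Bounds on $q(\mathbb T_\Delta)$.
\end{center}

The best possible statement of this kind would replace $10(\Delta-1)$ by $\Delta^\Delta/(\Delta-1)^{\Delta-1}$. We neither prove nor disprove it. On the particular graphs $\mathbb Z$ and $\mathscr S^3_{(1,1,\infty)}$, the explicit formulas of \cite{HL15,LT} reach smaller values of $q$ than our general argument.

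As an example, let $H$ be a square of $\mathbb Z^2$, with colors listed in cyclic order, and put $Z=q^2(q-1)(q-2)(q^2-3q+1)$. Solving \eqref{eq:LS} gives
\[
P_H(1212)=\frac{q^2-6q+8}{Z},\qquad P_H(1213)=\frac{q^2-4q+5}{Z},\qquad P_H(1234)=\frac{q^2-2q+2}{Z}.
\]

The proof also allows each vertex to have its own distribution of colors, and hence its own list. By \eqref{eq:lower}, the hypothesis below is optimal within a factor $11/e$.

\begin{theorem}\label{thm:weights}
Let $G$ have maximum degree at most $\Delta$, where $\Delta\ge2$. For each vertex $v$, let $p_v$ be a probability vector on $[q]$ with all entries at most $1/(11(\Delta-1))$. Then $G$ has a $1$-dependent $q$-coloring with $\mathbb P(X_v=a)=p_v(a)$ for all $v$ and $a$. Its law is invariant under all automorphisms and permutations of the colors that preserve the family $(p_v)$.
\end{theorem}

We describe $P_H$ as a linear projection of the product measure, from which all the required identities follow. The projection is built one vertex at a time, in loose analogy with Wenzl's recursion \cite{W}. Positivity is proved by induction on ratios of probabilities, as in proofs of the local lemma \cite{Sh,SS}. On $\mathbb Z$, Flin, Li and Suomela \cite{FLS} recently used a related strategy: they solve a linear operator equation and deduce positivity when $q$ is large.

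\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{sc2} explains where \eqref{eq:LS} comes from and introduces the projection. Theorems \ref{thm:main} and \ref{thm:weights} are proved together in Section \ref{sc3}. Section \ref{sc4} lists open problems.

\section{Background on the least-squares recursion}\label{sc2}

Let $G$ be a finite graph with a probability vector $p_v$ on $[q]$ at each vertex, and let $L_v$ be the support of $p_v$. Induced subgraphs inherit these vectors. For Theorem \ref{thm:main}, every $p_v$ is uniform on $[q]$; we call this the \emph{uniform case}.

Let $\cF(G)$ be the space of real functions on $\prod_vL_v$, and let $\cM(G)$ be the subspace of those that vanish on improper colorings. For the empty graph both spaces are $\mathbb R$. We write $f\otimes g$ for the product of functions of disjoint sets of coordinates. Set
\[
p_G=\bigotimes_vp_v,\qquad \langle f,g\rangle=\sum_{\bf x}\frac{f({\bf x})g({\bf x})}{p_G({\bf x})},
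\]
and let $\sM_v:\cF(G)\to\cF(G-v)$ denote summation over $x_v$.

Call $\phi\in\cM(G)$ \emph{null} if $\sM_v\phi=0$ for every $v$. Two functions satisfying the constraints in \eqref{eq:LS} differ by a null function. So a function that satisfies the constraints and is orthogonal to all null functions is the unique minimizer. The next observation is our reason for considering \eqref{eq:LS}.

\begin{lemma}\label{lem:HL}
In the uniform case with $q\ge4$, let $G$ be a path on $n\ge1$ vertices. Then $\langle\phi,P^*\rangle=0$ for every null $\phi$.
\end{lemma}

\begin{proof}
Since $\phi$ vanishes on improper words, we may substitute \eqref{eq:HL} into $\sum_{\bf x}\phi({\bf x})P^*({\bf x})$. The $j$th term is a multiple of $\sum_{\bf x}\phi({\bf x})P^*(\widehat{\bf x}_j)$. This is zero, as one sees by summing over $x_j$ first.
\end{proof}

For the proofs we use a linear description of the minimizer. For $a\in L_v$, let $e_{v,a}=\delta_a-p_v$, a function of $x_v$ with sum zero. Let $\cI(G)\subseteq\cF(G)$ be the linear span of the functions
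\begin{equation}\label{eq:gen}
e_{v,a}\otimes e_{w,a}\otimes g,\qquad v\sim w,\quad a\in L_v\cap L_w,\quad g\in\cF(G-v-w).
\end{equation}
Subtracting such a function can remove mass from the event $x_v=x_w=a$, and it changes no marginal that omits $v$ or $w$. We write $f\equiv f'$ if $f-f'\in\cI(G)$. Directly from the definitions,
\begin{equation}\label{eq:marg}
\sM_v\,\cM(G)\subseteq\cM(G-v),\qquad \sM_v\,\cI(G)\subseteq\cI(G-v),
\end{equation}
and, for any partition of the vertices into sets $U$ and $W$,
\begin{equation}\label{eq:tensor}
\cI(G[U])\otimes\cF(G[W])\subseteq\cI(G).
\end{equation}

\begin{lemma}\label{lem:unique}
Every null function is orthogonal to $\cI(G)$ and to all functions $p_v\otimes g$ with $g\in\cF(G-v)$. Moreover, $\cM(G)\cap\cI(G)=\{0\}$.
\end{lemma}

\begin{proof}
If $\phi$ is null, then $\langle\phi,p_v\otimes g\rangle=\langle\sM_v\phi,g\rangle=0$. Expand \eqref{eq:gen} into four terms. The term $\delta_a\otimes\delta_a\otimes g$ vanishes on proper colorings, and each of the other three has a factor $p_v$ or $p_w$. Hence all four are orthogonal to $\phi$.

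For the last claim we use induction on the number of vertices. For the empty graph, $\cI(G)=\{0\}$. If $\phi\in\cM(G)\cap\cI(G)$, then \eqref{eq:marg} and the induction hypothesis give $\sM_v\phi=0$ for every $v$. So $\phi$ is null and lies in $\cI(G)$, which forces $\langle\phi,\phi\rangle=0$.
\end{proof}

\begin{definition}\label{def:can}
A \textbf{canonical weight} on $G$ is a function $P_G\in\cM(G)$ with $P_G\equiv p_G$.
\end{definition}

By Lemma \ref{lem:unique} there is at most one canonical weight. From now on $P_G$ has this meaning; Proposition \ref{prop:cons}(4) shows that it agrees with \eqref{eq:LS}.

\section{Construction of a $1$-dependent $q$-coloring of a bounded degree graph}\label{sc3}

In Section \ref{sc31} we show that a canonical weight satisfies all the identities we need. Section \ref{sc32} reduces its existence to a fixed point problem. In Section \ref{sc33} we solve that problem and prove positivity.

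\subsection{Consistency and one-dependence conditions}\label{sc31}

\begin{proposition}\label{prop:cons}
Suppose that the finite graph $G$ has a canonical weight $P_G$.
\begin{enumerate}
\item[(1)] For each vertex set $U$, the marginal of $P_G$ on $U$ is the canonical weight of $G[U]$. In particular, $P_G$ has total mass $1$ and its marginal at $v$ is $p_v$.
\item[(2)] If $U$ and $W$ are disjoint and no edge joins them, then $P_{G[U\cup W]}=P_{G[U]}\otimes P_{G[W]}$.
\item[(3)] Relabeling the vertices and the colors, together with the vectors $p_v$, carries $P_G$ to the canonical weight of the relabeled graph.
\item[(4)] If $G$ is nonempty, then $P_G$ is orthogonal to all null functions. In the uniform case it is the function given by \eqref{eq:LS}.
\item[(5)] In the uniform case with $q\ge4$, if $G$ is a path then $P_G=P^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Apply \eqref{eq:marg} repeatedly, using $\sM_vp_G=p_{G-v}$. If $|U|\le1$, then $\cI(G[U])=\{0\}$, so $P_{G[U]}=p_{G[U]}$.

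(2) The product belongs to $\cM(G[U\cup W])$. By \eqref{eq:tensor},
\[
P_{G[U]}\otimes P_{G[W]}\equiv p_{G[U]}\otimes P_{G[W]}\equiv p_{G[U]}\otimes p_{G[W]},
\]
so it is the canonical weight.

(3) A relabeling carries $\cM(G)$, $\cI(G)$ and $p_G$ to the corresponding objects of the new graph.

(4) Write $P_G=p_G+(P_G-p_G)$ and apply Lemma \ref{lem:unique} to both terms. By (1) and induction on the number of vertices, $P_G$ satisfies the constraints in \eqref{eq:LS}. It is therefore the unique minimizer.

(5) We use induction on the length of the path. Since $P^*$ is stationary and $1$-dependent, $\sM_vP^*$ is the product of the laws $P^*$ on the components of $G-v$. By (1), (2) and the induction hypothesis, this product is $\sM_vP_G$. Hence $\phi=P^*-P_G$ is null. It is orthogonal to $P^*$ by Lemma \ref{lem:HL}, and to $P_G$ by (4). Thus $\langle\phi,\phi\rangle=0$.
\end{proof}

\subsection{Adding a vertex}\label{sc32}

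Let $v$ be a vertex of $G$, and put $H=G-v$. For $\sigma\in\cM(H)$, let $\sE_v\sigma$ denote the element of $\cM(G)$ such that
\[
\sE_v\sigma\equiv p_v\otimes\sigma,
\]
if there is one. It is unique by Lemma \ref{lem:unique}. So $\sE_v$ is a linear map defined on a subspace of $\cM(H)$. If $P_H$ exists and belongs to that subspace, then \eqref{eq:tensor} gives
\begin{equation}\label{eq:EP}
P_G=\sE_vP_H.
\end{equation}

We now express $\sE_v$ through the analogous maps of the smaller graph $H$. Assume that for each neighbor $w$ of $v$, the map $\sE_w:\cM(H-w)\to\cM(H)$ is defined everywhere. Order the neighbors of $v$ arbitrarily. For $a\in L_v$ and a coloring ${\bf y}$ of $H$, let $\chi_{w,a}({\bf y})$ be the indicator that $w$ is the first neighbor of $v$ with color $a$. Put
\[
\chi_a=1-\sum_{w\sim v}\chi_{w,a},\qquad A=\sum_{a\in L_v}p_v(a)\chi_a,\qquad
\sJ_af=\sum_{w\sim v}\sE_w\sM_w(\chi_{w,a}f)\quad\text{for }f\in\cM(H).
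\]
Thus $\chi_a$ indicates that $a$ is available at $v$, and $A$ is the total weight of the available colors. Assume that $A>0$ everywhere. Given $\sigma\in\cM(H)$, define an affine map $\Psi$ on families $\tau=(\tau_a)_{a\in L_v}$ of elements of $\cM(H)$ by
\begin{equation}\label{eq:Psi}
\Psi(\tau)_a=\frac{\sigma-S}{A}+\sJ_a\tau_a,\qquad\text{where}\quad S=\sum_{b\in L_v}p_v(b)\,\chi_b\,\sJ_b\tau_b.
\end{equation}
Products and quotients here are pointwise.

\begin{lemma}\label{lem:fix}
If $\Psi(\tau)=\tau$, then $\sE_v\sigma$ exists, and
\begin{equation}\label{eq:E}
(\sE_v\sigma)(a,{\bf y})=p_v(a)\,\chi_a({\bf y})\,\tau_a({\bf y}).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi$ be the right side of \eqref{eq:E}. It lies in $\cM(G)$. Put $t=(\sigma-S)/A$, so that $\tau_a=t+\sJ_a\tau_a$. Then
\[
\sum_ap_v(a)\chi_a\tau_a=At+S=\sigma.
\]
Since $\sum_ap_v(a)e_{v,a}=0$, it follows that
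\begin{equation}\label{eq:diff}
\Phi-p_v\otimes\sigma=\sum_ap_v(a)\,e_{v,a}\otimes\chi_a\tau_a=\sum_ap_v(a)\,e_{v,a}\otimes(\chi_a\tau_a-t).
\end{equation}
Let $\rho_{w,a}=\sM_w(\chi_{w,a}\tau_a)$. If $a\notin L_w$, then $\chi_{w,a}=0$. Otherwise $\chi_{w,a}\tau_a=\delta_a\otimes\rho_{w,a}$, with $\delta_a$ placed at $w$. With sums taken over the neighbors $w$ of $v$ for which $a\in L_w$, we get
\[
\chi_a\tau_a-t=\sJ_a\tau_a-\sum_w\chi_{w,a}\tau_a
=\sum_w\big(\sE_w\rho_{w,a}-\delta_a\otimes\rho_{w,a}\big)
\equiv-\sum_we_{w,a}\otimes\rho_{w,a}
\]
modulo $\cI(H)$. By \eqref{eq:tensor} and \eqref{eq:gen}, each term of the last sum in \eqref{eq:diff} lies in $\cI(G)$.
\end{proof}

\subsection{Nonnegativity conditions}\label{sc33}

Put $r=\Delta-1\ge1$. Throughout this subsection we assume one of the following:
\begin{enumerate}
\item[(U)] every $p_v$ is uniform on $[q]$, and $q\ge10r$;
\item[(W)] $p_v(a)\le1/(11r)$ for all $v$ and $a$.
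\end{enumerate}
In either case $p_v(a)\le0.1/r$. The maps $\sE_v$ need not preserve nonnegativity, so our induction keeps track of how far they are from doing so. Inequalities between functions are pointwise, and all decimals are exact.

\begin{proposition}\label{prop:pos}
Let $G$ be a finite graph of maximum degree at most $\Delta$.
\begin{enumerate}
\item[(a)] $P_G$ exists and is strictly positive on the proper colorings in $\prod_vL_v$.
\item[(b)] If $\deg v\le r$, then $\sE_v$ is defined on all of $\cM(G-v)$. Moreover, for real numbers $\ell\le h$, the bounds $\ell P_{G-v}\le\sigma\le hP_{G-v}$ imply
\[
\big(\ell-0.4(h-\ell)\big)P_G\le\sE_v\sigma\le\big(h+0.4(h-\ell)\big)P_G.
\]
\item[(c)] If $\deg v\le r$, then $P_G(a,{\bf y})\le\dfrac{0.135}{r}\,P_{G-v}({\bf y})$ for all $a\in L_v$ and all ${\bf y}$.
\end{enumerate}
\end{proposition}

The proof is by induction on the number of vertices, the empty graph being trivial. Fix a vertex $v$ of $G$, of degree $d$, and suppose that the proposition holds for $H=G-v$. Write
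\[
\mu=P_H,\qquad \mu_w=P_{H-w}=\sM_w\mu.
\]
Each neighbor $w$ of $v$ has degree at most $r$ in $H$, so (b) and (c) hold for $H$ and $w$. Let $\theta\in\{1,2\}$ satisfy $d\le\theta r$. The choice $\theta=2$ is always allowed, since $d\le r+1$. At most $d$ colors are unavailable at $v$, so
\begin{equation}\label{eq:A}
1-0.1\theta\le A\le1.
\end{equation}
The assumptions of Section \ref{sc32} are therefore met. The next lemma contains the main estimate.

\begin{lemma}\label{lem:est}
Let $h>0$, and suppose that $0\le\tau_a\le h\mu$ for all $a\in L_v$. Then
\begin{equation}\label{eq:J}
-0.054\,\theta h\,\mu\le\sJ_a\tau_a\le0.189\,\theta h\,\mu.
\end{equation}
If also $c\mu\le\sigma\le\mu$ with $c\ge0.14\,\theta h$, then
\begin{equation}\label{eq:box}
(c-0.194\,\theta h)\,\mu\le\Psi(\tau)_a\le\left(\frac{1+0.04\,\theta h}{1-0.1\,\theta}+0.189\,\theta h\right)\mu.
\end{equation}
\end{lemma}

\begin{proof}
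The function $\chi_{w,a}\tau_a$ vanishes unless $w$ has color $a$. So (c) for $H$ gives
\[
0\le\sM_w(\chi_{w,a}\tau_a)\le\frac{0.135\,h}{r}\,\mu_w.
\]
By (b) for $H$, its image under $\sE_w$ lies between $-0.054\,h\mu/r$ and $0.189\,h\mu/r$. Summing over the $d\le\theta r$ neighbors proves \eqref{eq:J}.

To bound $S$ at a given coloring ${\bf y}$, fix the set $B=\{b\in L_v:\chi_b({\bf y})=1\}$. By linearity,
\begin{equation}\label{eq:rho}
S({\bf y})=\sum_{w\sim v}(\sE_w\rho_w^B)({\bf y}),\qquad\text{where}\quad
\rho_w^B=\sum_{b\in B}p_v(b)\,\sM_w(\chi_{w,b}\tau_b).
\end{equation}
For every coloring ${\bf z}$ of $H-w$,
\[
0\le\rho_w^B({\bf z})\le\frac{0.1\,h}{r}\sum_{b\in L_w}\mu(b,{\bf z})=\frac{0.1\,h}{r}\,\mu_w({\bf z}).
\]
Apply (b) for $H$, evaluate at ${\bf y}$, and sum over $w$. Since ${\bf y}$ was arbitrary, we obtain
\[
-0.04\,\theta h\,\mu\le S\le0.14\,\theta h\,\mu.
\]
Hence $0\le(c-0.14\,\theta h)\mu\le\sigma-S\le(1+0.04\,\theta h)\mu$. Dividing by $A$, using \eqref{eq:A}, and adding \eqref{eq:J} gives \eqref{eq:box}.
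\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pos}]
For $\ell\le h$, let $K(\ell,h)$ be the set of families $\tau$ with $\ell\mu\le\tau_a\le h\mu$ for all $a$. It is nonempty, compact and convex. If $\Psi$ maps $K(\ell,h)$ into itself, then Brouwer's theorem provides a fixed point in that set, to which Lemma \ref{lem:fix} applies. We use this three times.

\smallskip
(a) Take $\sigma=\mu$, $c=1$, $\theta=2$ and $h=2.4$. For $\tau\in K(0,2.4)$, the bound \eqref{eq:box} reads
\[
0.0688\,\mu\le\Psi(\tau)_a\le(1.49+0.9072)\,\mu\le2.4\,\mu.
\]
So there is a fixed point, and it satisfies $\tau_a\ge0.0688\,\mu$. By \eqref{eq:EP}, \eqref{eq:E} and (a) for $H$, the weight $P_G$ exists and is strictly positive on proper colorings.

\smallskip
(b) Now let $d\le r$, and take $\theta=1$. Suppose first that $\frac27\mu\le\sigma\le\mu$. For $\tau\in K(0,1.46)$, the bound \eqref{eq:box} with $c=\frac27$ gives
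\begin{equation}\label{eq:146}
0\le\left(\tfrac27-0.28324\right)\mu\le\Psi(\tau)_a\le(1.176+0.27594)\,\mu\le1.46\,\mu.
\end{equation}
Therefore $\sE_v\sigma$ exists and is nonnegative.

Next let $\ell\mu\le\sigma\le h\mu$ with $\ell<h$; the case $\ell=h$ is immediate from \eqref{eq:EP}. Both functions
\[
\frac{\sigma-\big(\ell-0.4(h-\ell)\big)\mu}{1.4(h-\ell)}
\qquad\text{and}\qquad
\frac{\big(h+0.4(h-\ell)\big)\mu-\sigma}{1.4(h-\ell)}
\]
lie between $\frac27\mu$ and $\mu$, so they have nonnegative images under $\sE_v$. By linearity and \eqref{eq:EP}, $\sE_v\sigma$ exists and satisfies the stated bounds. Finally, every $\sigma\in\cM(H)$ lies between two multiples of $\mu$, by (a) for $H$.

\smallskip
(c) Again $d\le r$. Take $\sigma=\mu$. There are two cases.

\smallskip
\emph{Case 1: assumption} (W). By \eqref{eq:146} there is a fixed point in $K(0,1.46)$. Then \eqref{eq:E} gives
\[
P_G(a,{\bf y})\le\frac{1.46}{11r}\,\mu({\bf y})\le\frac{0.135}{r}\,\mu({\bf y}).
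\]

\emph{Case 2: assumption} (U). We show that $\Psi$ maps $K(0.75,1.35)$ into itself. This requires a better lower bound on the function $\rho_w^B$ in \eqref{eq:rho}. For a coloring ${\bf z}$ of $H-w$,
\[
\rho_w^B({\bf z})=\frac1q\sum_{b\in B'}\tau_b(b,{\bf z}),
\]
where $B'$ consists of the colors in $B$ that ${\bf z}$ does not use on a neighbor of $v$ preceding $w$. At most $d+(d-1)\le2r$ colors lie outside $B'$. So (c) for $H$ yields
\[
0.73\,\mu_w({\bf z})\le\sum_{b\in B'}\mu(b,{\bf z})\le\mu_w({\bf z}).
\]
For $\tau\in K(0.75,1.35)$ it follows that $0.5475\,\mu_w\le q\rho_w^B\le1.35\,\mu_w$. Put $\alpha=d/q\le0.1$. Since $0.4\,(1.35-0.5475)=0.321$, part (b) for $H$ and \eqref{eq:rho} give
\[
0.2265\,\alpha\,\mu\le S\le1.671\,\alpha\,\mu.
\]
In addition $1-\alpha\le A\le1$, and $(1-0.2265\,\alpha)/(1-\alpha)$ increases with $\alpha$. Hence
\[
0.8329\,\mu\le\frac{\mu-S}{A}\le\frac{0.97735}{0.9}\,\mu\le1.086\,\mu.
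\]
By \eqref{eq:J} with $\theta=1$ and $h=1.35$, we have $-0.0729\,\mu\le\sJ_a\tau_a\le0.25515\,\mu$. Adding the two bounds,
\[
0.76\,\mu\le\Psi(\tau)_a\le1.34115\,\mu.
\]
So there is a fixed point in $K(0.75,1.35)$, and \eqref{eq:E} gives
\[
P_G(a,{\bf y})\le\frac{1.35}{q}\,\mu({\bf y})\le\frac{0.135}{r}\,\mu({\bf y}).
\]
This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:weights}]
Let $G$ be finite or infinite. By Proposition \ref{prop:pos}(a), each finite induced subgraph $G[U]$ has a nonnegative canonical weight. By Proposition \ref{prop:cons}(1), these weights are consistent probability distributions on proper colorings, with one-vertex marginals $p_v$. Kolmogorov's extension theorem yields a $q$-coloring $X$ of $G$ with these cylinder probabilities.

Proposition \ref{prop:cons}(2) gives independence on finite sets at distance greater than one, and therefore on arbitrary such sets. Proposition \ref{prop:cons}(3) shows that the cylinder probabilities are unchanged by any automorphism or permutation of the colors that preserves $(p_v)$. This proves Theorem \ref{thm:weights}, and in the uniform case it proves (i) and (iii). Property (ii) is Proposition \ref{prop:cons}(5). The assertions about \eqref{eq:LS} follow from Propositions \ref{prop:cons}(4) and \ref{prop:pos}(a).
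\end{proof}

\section{Open problems}\label{sc4}

The following questions concern the gap left by Corollary \ref{cor} and the structure of the coloring.

\begin{enumerate}
\item Is $q(\mathbb T_\Delta)=\lceil\Delta^\Delta/(\Delta-1)^{\Delta-1}\rceil$ for every $\Delta\ge3$? In particular, do seven colors suffice on $\mathbb T_3$?
\item For which $q$ is \eqref{eq:LS} solvable and nonnegative on all finite graphs of maximum degree $\Delta$? Our proof bounds $\sE_v$ on arbitrary functions, although the theorem concerns only $\sE_vP_{G-v}$. We therefore expect that the constant $10$ can be lowered.
\item The law \eqref{eq:HL} can be sampled using Mallows permutations \cite{HHL}. Does the least-squares coloring of a tree have a comparable probabilistic description?
\end{enumerate}

\end{document}
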